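\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\bad}{\mathrm{bad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title[Masur--Veech volumes and reduction of tilings]{Masur--Veech volumes and reduction modulo $p$ of tilings of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A triangulation or a quadrangulation of the sphere with prescribed curvatures is an integer point of a stratum of $d$-differentials. It is also a Belyi map. We prove that in every stratum in genus $0$, the proportion of these maps of degree at most $M$ which have bad reduction at a prime $p$ is at most $C/p$, where $C$ depends only on the stratum. We prove the same bound for square-tiled surfaces in every stratum of Abelian or quadratic differentials, in every genus. No condition is imposed on the monodromy groups. As a consequence, these Masur--Veech volumes count tame covers in characteristic $p$ with relative error $O(1/p)$, and a random tiling has on average $O(\log\log M)$ primes of bad reduction.
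\end{abstract}
\maketitle

\section{Introduction}
\subsection{Tilings, volumes and branched covers}
The Masur--Veech volume of a stratum of $d$-differentials, $d\in\{1,2,3,4,6\}$, is the leading coefficient in the count of tilings by squares or triangles with prescribed curvatures \cite{Th98,EO01,EO06,En21,KN20}. In genus $0$ it is given by Kontsevich's formula when $d=2$ \cite{AEZ16}, and by the recursion of Nguyen \cite{Ng23} when no order is divisible by $d$. A tiling is also a branched cover, so the counting problem makes sense over any algebraically closed field. This paper is about the problem in positive characteristic.

Let $d\in\{2,3,4,6\}$, let $E$ be an elliptic curve with a faithful action of $\mu_d$ fixing the origin, and let $Y=E/\mu_d\simeq\Pb^1$. The branch points of $E\to Y$ are the \emph{orbifold points}. Their orders $e(y)$ are $(2,2,2,2)$, $(3,3,3)$, $(4,4,2)$ or $(6,3,2)$. We place them at $0,1,\infty$, with a fourth point $\lambda$ if $d=2$, and put
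\[
q_0=\prod_{y\neq\infty}(s-y)^{d/e(y)-d}\,ds^d .
\]
A \emph{type} $\tau$ is a list of $n\geq1$ pairs $(y_i,m_i)$, where $y_i$ is an orbifold point and $m_i\geq1$. A \emph{cover of type $\tau$} is a finite separable map $f:X\to Y$ from a smooth connected curve with distinct marked points $x_1,\dots,x_n$, such that
\begin{itemize}
\item $f$ is branched only over the orbifold points,
\item $f(x_i)=y_i$, with ramification index $m_i$,
\item every unmarked point above an orbifold point $y$ has index $e(y)$.
\end{itemize}
Put $\alpha_i=m_i/e(y_i)$ and $k_i=d(\alpha_i-1)$. Then $f^*q_0$ has divisor $\sum k_ix_i$, and over $\C$ it defines a flat metric with cone angles $2\pi\alpha_i$. The genus is given by $\sum(1-\alpha_i)=2-2g$.

Suppose that all the $y_i$ are the same point, of order $d$. Over $\C$, covers of type $\tau$ are then triangulations if $d=6$, quadrangulations if $d=4$, and square-tiled surfaces if $d=2$ and $\lambda=-1$. The marked vertices have valencies $m_i$, and the degree is respectively $3$, $4$ or $2$ times the number of tiles. Square-tiled surfaces for which $f^*q_0$ is a square belong to a stratum of Abelian differentials, and we always count them separately from the others. For a nonempty stratum of dimension $D$, the number of tilings of degree at most $M$ is asymptotic to $c_\tau M^D$, where $c_\tau>0$ is the Masur--Veech volume up to normalization. In genus $0$ we have $D=n-2$.

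\subsection{Statements of the main results}
Let $p$ be a prime, $\kk=\overline{\mathbb F}_p$, $W$ the ring of Witt vectors of $\kk$, and $K=\C_p$. Fix an embedding $\overline\Q\subset K$. If $d=2$, we allow any $\lambda\in W$ with $\lambda\not\equiv0,1$ modulo $p$. A cover over $K$ has \emph{good reduction} if it extends to a cover of smooth curves over the valuation ring whose special fiber has the same type. Primes dividing $6m_1\cdots m_n$ are counted as bad. Denote by $h^F_\tau(N)$ the number of covers of type $\tau$ and degree $N$ over $F\in\{K,\kk\}$. Tame covers lift uniquely, so for the other primes the number of covers with bad reduction is
\[
\bad_\tau(N)=h^K_\tau(N)-h^\kk_\tau(N).
\]

By Grothendieck's theorem, a cover has good reduction if $p$ does not divide the order of its monodromy group \cite{SGA1}. This is the case if $p>N$. The results of Raynaud \cite{Ra99}, Wewers \cite{We03}, Obus \cite{Ob17} and, for covers of elliptic curves, Phillips \cite{Ph17} concern groups with cyclic Sylow $p$-subgroups. Exact counts in characteristic $p$ are known for special ramification data \cite{BW04,Os06,BO11}. Tilings of large degree fall outside these results. Indeed, if some $m_i$ does not divide $e(y_i)$, the monodromy group contains a nontrivial element of bounded support. If the group is primitive and $N$ is large, it then contains the alternating group $A_N$, by Jordan's theorem. We show that good reduction is nevertheless the rule.

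\begin{Theorem}\label{th:sphere}
Let $d\in\{2,3,4,6\}$ and let $\tau$ be any type of genus $0$ with $n$ marked points. There is a constant $C=C(\tau)$ such that for every prime $p$ and every $M\geq1$,
\begin{equation}\label{eq:main}
\sum_{N\leq M}\bad_\tau(N)\leq \frac{C}{p}\,M^{n-2}.
\end{equation}
\end{Theorem}

\begin{Theorem}\label{th:squares}
Fix a stratum of Abelian differentials, or of quadratic differentials with at most simple poles, of any genus and of dimension $D$. Let $\tau$ be the type of its square-tiled surfaces. There is a constant $C$ such that for every prime $p$, every $\lambda$ as above and every $M\geq1$,
\[
\sum_{N\leq M}\bad_\tau(N)\leq \frac{C}{p}\,M^{D}.
\]
\end{Theorem}

Since $\sum_{p\leq M}1/p\sim\log\log M$, we get at once

\begin{Corollary}
Consider the triangulations or the quadrangulations of the sphere in a nonempty stratum, or the square-tiled surfaces in a nonempty stratum of any genus.
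\begin{itemize}
\item[(a)] A uniformly chosen tiling of degree at most $M$ has good reduction at $p$ with probability $1-O(1/p)$, uniformly in $M$.
\item[(b)] The number of covers of this type in characteristic $p$ satisfies
\[
\limsup_{M\to\infty}\Big|\,M^{-D}\sum_{N\leq M}h^\kk_\tau(N)-c_\tau\Big|=O(1/p).
\]
\item[(c)] Choose one place of $\overline\Q$ above each prime. The average number of these places at which a tiling of degree at most $M$ has bad reduction is $O(\log\log M)$.
\end{itemize}
\end{Corollary}

\begin{Remark}\hfill
\begin{itemize}
\item The order $1/p$ cannot be improved in general. Let $d\geq3$, and take one marked point of index $1$ over each orbifold point. The covers are induced by the endomorphisms of $E$ lying in some fixed classes modulo $6$. For large $p\equiv1 \pmod d$, a proportion $1/p$ of them become inseparable.
\item We do not determine the limit of the proportion for fixed $p$. We do not treat $d\geq3$ in positive genus.
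\end{itemize}
\end{Remark}

\subsection{Organization}
In \S\ref{sec:prelim} we collect facts on tame covers. In \S\ref{sec:convex} we treat the types whose angles are all less than $2\pi$. There we use the ball quotients of Deligne--Mostow and Thurston \cite{DM86,Th98}, Siegel's formula as in \cite{ES18}, and homomorphisms from $E$ in the manner of \cite{KR14}.

Theorem~\ref{th:sphere} is proved in \S\ref{sec:rec} by induction on $n$. As in \cite{Ng23}, the recursion comes from the degenerations of a $d$-differential at the boundary of $\overline{\mathcal M}_{0,n}$. We derive it on a Hurwitz curve, so that it counts covers exactly and holds in characteristic $p$. The curve then has additional boundary points. We do not describe them, but bound their contribution by comparing the degrees of the cross-ratios in the two characteristics. The reduction of Hurwitz curves was used to count covers in \cite{BW04,BO11}, and tame degenerations were used to construct covers in \cite{Bo09}.

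Theorem~\ref{th:squares} is proved in \S\ref{sec:squares} by a surgery on $p$-adic curves, in the spirit of Raynaud's auxiliary covers \cite{Ra99}. Appendix~\ref{sec:app} contains an elementary estimate.

\section{Tame covers and their reduction}\label{sec:prelim}
The constants in $\ll$ and $O(\cdot)$ depend only on the type. Small primes are absorbed in the constant $C$, because the total number of covers is $O(M^D)$; for general types of genus $0$ this is part of \eqref{eq:point} below. So we assume that $p$ is large in terms of $\tau$. In particular $p\geq7$, and $p$ exceeds all the $m_i$ and $k_i$.

\subsection{Three standard facts}\hfill

\noindent\textbf{(H)} \emph{Hurwitz spaces} \cite{Fu69,We99}. Fix a degree, and ramification indices prime to $p$. Over $W$, the moduli stack of covers of $\Pb^1$ with these data is separated, \'etale and of finite type over the configuration space of the branch points. It is finite over it in characteristic $0$.

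\smallskip
\noindent\textbf{(P)} \emph{Purity and Abhyankar's lemma} \cite[X.3, XIII.5]{SGA1}. Let $S$ be a connected regular flat $W$-scheme. Consider a cover of the generic fiber of $\Pb^1_S$, branched along disjoint sections with indices prime to $p$. If it is unramified at the generic point of the fiber over each codimension one point of $S$, then it extends to a family of covers of smooth curves over $S$, with constant ramification data.

\smallskip
\noindent\textbf{(F)} \emph{Formal patching} \cite{HS99,We99}. Let $f_0:X_0\to\Pb^1$ be finite and generically \'etale, with $X_0$ reduced. A deformation of $f_0$ over a complete local Noetherian ring is the same as a collection of deformations of its completions at the points where it is not \'etale.

\begin{Lemma}\label{lm:type}
Let $f:X\to Y$ be separable, over $K$ or $\kk$. If $f(x_i)=y_i$ and $\operatorname{div}(f^*q_0)=\sum k_ix_i$, then $f$ has type $\tau$.
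\end{Lemma}
\begin{proof}
Take a point of index $m$ above a point of order $e$, with $e=1$ off the orbifold points. The order of $f^*q_0$ there is $d(m/e-1)$ if the ramification is tame. It is at least $dm/e\geq p$ if the ramification is wild, which is therefore excluded.
\end{proof}

\subsection{Norms of differentials}
Let $\Omega$ be a complete algebraically closed non-Archimedean field of residue characteristic different from $2$ and $3$, over which the orbifold points have distinct reductions. We use Berkovich curves, for which we refer to \cite{BPR13}. Discs and annuli are open. A finite map to $\Pb^1$ has a reduction at each preimage of the Gauss point, and the degrees of these reductions add up to the degree of the map. By (P), a cover over $K$ with indices prime to $p$ has good reduction if all these reductions are separable. We will glue analytic curves along annuli. Recall that proper analytic curves and their meromorphic functions are algebraic \cite{FP04}.

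If $\xi$ is the point of the $w$-line given by the supremum norm on $\{|w-a|\leq r\}$, put
\[
|\varphi\,dw^d|_\xi=|\varphi|_\xi\,r^d,\qquad \|q\|=\sup_\xi|q|_\xi .
\]
These norms do not depend on the coordinate $w$.

\begin{Lemma}\label{lm:norm}
Let $f:\Pb^1\to Y$ be a separable map of degree $N$ over $\Omega$. Let $Z$ be the set of points where the order of $f^*q_0$ is not divisible by $d$.
\begin{itemize}
\item[(a)] A disc containing at most one point of $Z$ is mapped into a residue disc of $Y$.
\item[(b)] If $N$ is nonzero in the residue field, then $\|f^*q_0\|=1$.
\item[(c)] If moreover the points of $Z$ have distinct reductions, then $f$ reduces to a separable map $\bar f$ of degree $N$, and $f^*q_0$ reduces to $\bar f^*q_0$.
\end{itemize}
\end{Lemma}
\begin{proof}
(a) The normalized pullback of $E\to Y$ is obtained by extracting a $d$-th root of $f^*q_0$. Units on a disc have $d$-th roots, so above our disc this pullback is a disjoint union of discs. A map from a disc to $E$ lands in one residue disc. Otherwise it would induce a nonconstant map from a rational curve to the reduction of $E$.

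(b) Every rational function satisfies $|dh|_\xi\leq|h|_\xi$. Near an orbifold point with coordinate $s$, the form $q_0$ is a unit times $s^{d/e}(ds/s)^d$. Elsewhere it is a unit times $ds^d$. Hence $|f^*q_0|_\xi\leq1$. Equality holds at a preimage of the Gauss point where the reduction is separable, and one of these reductions has degree nonzero in the residue field.

(c) By (a), the Gauss point is the only preimage of the Gauss point.
\end{proof}

\subsection{The inductive statement}
Let $\sigma_{-1}(N)=\sum_{a|N}1/a$. For a positive definite rational binary quadratic form $Q$, let $r_Q(N)$ be the number of integer solutions of $Q=N$. Let $\Uc$ be the set of finite sums of such functions. We say that a type of genus $0$ is \emph{controlled} if \eqref{eq:main} holds and
\begin{equation}\label{eq:point}
h^K_\tau(N)\leq N^{n-3}u(N)\quad\text{for some }u\in\Uc .
\end{equation}
By Lemma~\ref{lm:arith}, the bound \eqref{eq:point} shows that there are $O(M^{n-2})$ covers of degree at most $M$, and that $O(M^{n-2}/p)$ of them have degree divisible by $p$. Thus, \emph{once \eqref{eq:point} is known, it suffices to prove \eqref{eq:main} for $p\leq M$, with the sum restricted to $p\nmid N$.}

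\section{Convex types}\label{sec:convex}
A type of genus $0$ is \emph{convex} if $\alpha_i<1$ for all $i$.

\begin{Proposition}\label{prop:convex}
Convex types are controlled.
\end{Proposition}

If $d=2$, then $n=4$ and $f$ is the quotient of an \'etale map of degree $N$ between curves of genus one. There are $O(N\sigma_{-1}(N))$ such covers, and the order of the monodromy group divides $2N$. This proves the proposition for $d=2$. From now on $d\geq3$, and $\Oc=\Z[\mu_d]$.

\subsection{Prym varieties}
Take distinct points $x_i$ and numbers $\alpha_i\in(0,1)\cap\frac1d\Z$ with integer sum. Let $\hat X$ be the smooth, possibly disconnected, curve $y^d=\prod(w-x_i)^{d(1-\alpha_i)}$. Let $A$ be the largest abelian subvariety of its Jacobian on which $\Z[\Z/d]$ acts through $\Oc$. We endow $A$ with the induced polarization. The holomorphic forms $P(w)dw/y$ make up an eigenspace of dimension $r=\sum(1-\alpha_i)-1$. The conjugate eigenspace has dimension $n-2-r$. We say that $A$ has signature $(r,n-2-r)$. Thus $E$ has signature $(1,0)$, and convex types are those with $r=1$.

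Let $E'$ be $E$ with the conjugate action. As $\Oc$ is principal, an abelian variety of signature $(0,j)$ in characteristic $0$ is $\Oc$-isomorphic to $E'^j$. For $\psi:E\to A$, let $\deg\psi$ be the degree of the pullback of the polarization. This is a positive definite integral quadratic form in $\psi$.

A cover $f$ of convex type and degree $N$ lifts to an equivariant map $\hat f:\hat X\to E$. The pullback $\phi=\hat f^*:E\to A$ is $\Oc$-linear, and $\deg\phi=N$. Isomorphisms of pairs $(A,\phi)$ are required to respect the action and the polarization.

\begin{Lemma}\label{lm:prym}
A pair $(A,\phi)$ comes from $O(1)$ covers, and \eqref{eq:point} holds.
\end{Lemma}
\begin{proof}
The period map is a local isomorphism \cite[Prop.~3.9]{DM86}. So the algebraic map which sends a point of $\mathcal M_{0,n}$ to $A$ has finite fibers, necessarily of bounded cardinality. The automorphism group of $A$ has bounded order. Finally, $\phi$ determines $\hat f$ up to a locally constant equivariant map $\hat X\to E$. There are $O(1)$ such maps, since each component of $\hat X$ has a nontrivial stabilizer.

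The Hermitian lattice $L=H_1(A,\Z)$ has signature $(1,n-3)$ and does not depend on the points $x_i$. The map $\phi$ is given by a vector of $L$ whose norm is a fixed positive multiple of $N$. This vector also determines the Hodge structure. So it suffices to count the $U(L)$-orbits of such vectors. For $n=3$ their number is at most $r_Q(N)$ for a binary form $Q$. For $n\geq4$ the stabilizers are finite of bounded order. Siegel's mass formula then bounds the number of orbits by a constant times $N^{n-3}$ times the product of the local densities. For a fixed quadratic form in at least four variables, this product is $O(\sigma_{-1}(N))$.
\end{proof}

We denote reductions by a subscript $0$.

\begin{Lemma}\label{lm:lift}
If $p\nmid N$, then $A$ has good reduction, and $(A_0,\phi_0)$ determines $(A,\phi)$.
\end{Lemma}
\begin{proof}
The orthogonal complement of $\phi(E)$ has signature $(0,n-3)$. So $A$ is the quotient of $E\times E'^{\,n-3}$ by a subgroup of order prime to $p$. An isomorphism between the reductions of two pairs is the identity on $E_0$ and preserves the complements. It lifts on the complements, because $\operatorname{End}_\Oc(E'_0)=\Oc$. The lift matches the two subgroups, since their order is prime to $p$. It matches the polarizations, since reduction of homomorphisms is injective.
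\end{proof}

\subsection{Proof of Proposition~\ref{prop:convex}}
Let $f$ have bad reduction and degree $N\leq M$, with $p\nmid N$ and $p\leq M$. By Lemmas~\ref{lm:prym} and \ref{lm:lift}, it suffices to count the possible pairs $(A_0,\phi_0)$.

By Lemmas~\ref{lm:norm}(c) and \ref{lm:type}, the stable reduction of $(\Pb^1,x_1,\dots,x_n)$ is reducible. Let $X_\nu$ be its components, and let $n_\nu\geq3$ be the number of special points on $X_\nu$. Then $\sum(n_\nu-2)=n-2$. There are finitely many dual trees, and we fix one. The curve $\hat X$ has a semistable reduction made of cyclic covers $\hat X_\nu\to X_\nu$. Let $A_\nu$ be their Prym varieties. The Jacobian of the reduction is an extension of $\prod\operatorname{Jac}(\hat X_\nu)$ by a torus. Since $A$ has good reduction, we obtain an isogeny
\[
A_0\longrightarrow\prod_\nu A_\nu
\]
compatible with the polarizations. Its degree is therefore bounded. Comparing dimensions, we see that $\dim A_\nu=n_\nu-2$ and that $\hat X_\nu$ is branched over every special point. Let $\phi_\nu:E_0\to A_\nu$ be the components of $\phi_0$. They are induced by the reductions $\hat X_\nu\to E_0$ of $\hat f$, and $\sum\deg\phi_\nu=N$. The pairs $(A_\nu,\phi_\nu)$ determine $(A_0,\phi_0)$ up to $O(1)$ choices.

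The signatures add up to $(1,n-3)$. So one factor, of index $\nu_0$, has signature $(1,n_{\nu_0}-3)$, and the others have signature $(0,n_\nu-2)$.

Let $\nu\neq\nu_0$. Lifting $X_\nu$ with its special points to characteristic $0$ shows that $A_\nu\simeq E_0'^{\,n_\nu-2}$, with a polarization determined by the tree. Every $\psi\in\Hom_\Oc(E_0,A_\nu)$ vanishes on the Lie algebra, so $p$ divides $\deg\psi$. This lattice has rank at most $2(n_\nu-2)$, as one sees on Tate modules. By packing balls, there are $O((M/p)^{n_\nu-2})$ choices for $\phi_\nu$.

It also follows that $p\nmid\deg\phi_{\nu_0}$, so $\hat X_{\nu_0}\to E_0$ is separable. The pullback of the invariant form of $E_0$ spans the one-dimensional eigenspace, so it is a multiple of $dw/y$. By Lemma~\ref{lm:type}, the map $X_{\nu_0}\to Y$ is a cover of a convex type with $n_{\nu_0}$ marked points. By Lemma~\ref{lm:prym} there are $O(M^{n_{\nu_0}-2})$ such covers.

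There is at least one $\nu\neq\nu_0$, so the product of these bounds is $O(M^{n-2}/p)$. \qed

\begin{Remark}
If $p\equiv1\pmod d$, then $E_0$ is ordinary and $\Hom_\Oc(E_0,E'_0)=0$. The whole degree is then carried by $X_{\nu_0}$, so (P) gives good reduction. Thus a cover of convex type has good reduction at every large prime $p\equiv 1\pmod d$ which does not divide its degree. Here ``large'' depends only on the type.
\end{Remark}

\section{Recursive formula}\label{sec:rec}
\subsection{Statement of the formula}
Let $\tau$ be a type of genus $0$ with $\alpha_1>1$. Write $y=y_1$, $e=e(y)$ and $m=m_1-e\geq1$. We modify $\tau$ as follows: the index at $x_1$ is lowered to $m$, and we add a simple ramification point $z$ whose image $t=f(z)$ is not an orbifold point. These covers have no automorphisms. Let $\Hc$ be their moduli scheme over $W$, in degree $N$. By (H), the map $t:\Hc\to Y$ is \'etale.

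Choose the coordinate $w$ on the source so that $x_1=0$, $x_2=1$, $x_3=\infty$. Then
\[
f^*q_0=c\,(w-z)^d\,q',\qquad q'=w^{k_1-d}\prod_{i\neq1,3}(w-x_i)^{k_i}\,dw^d .
\]
The functions $c$ and $z$ are units on $\Hc$. So are the cross-ratios $\rho$ of the ordered quadruples of distinct points among $x_1,\dots,x_n$.

Let $F\in\{K,\kk\}$, now with the trivial valuation. For $a\in Y(F)$, let $\Omega_a$ be the completed algebraic closure of the local field of $Y_F$ at $a$. We normalize its valuation $v$ by $v(\varepsilon)=1$ for a local parameter $\varepsilon$, and put $|\cdot|=\exp(-v)$ and $v^+=\max(v,0)$. A \emph{germ over $F$} is a lift to $\Hc$ of the natural map $\Spec\Omega_a\to Y$, for some $a$. On the smooth completion of $\Hc_F$, a point where $t$ has ramification index $j$ gives $j$ germs, on which $v$ is $1/j$ times the order of vanishing. Hence every unit $\varphi$ on $\Hc_F$ satisfies
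\begin{equation}\label{eq:product}
\sum_{\text{germs}}v(\varphi)=0,\qquad \sum_{\text{germs}}v^+(\varphi)=\deg\varphi .
\end{equation}
To each germ we associate
\[
\delta=\sum_\rho v^+(\rho),\qquad \theta=\frac{v(c)}{d}+v(z).
\]
A germ is \emph{degenerate} if $\delta>0$, that is, if the $x_i$ do not have distinct reductions.

\begin{Proposition}\label{prop:rec}
Assume that $N\neq0$ in $F$. Then
\begin{equation}\label{eq:rec}
h^F_\tau(N)=-\sum_{\text{degenerate germs}}\theta,
\end{equation}
and every degenerate germ satisfies $|\theta|\ll\delta$. The implied constant is independent of $p$ and $N$.
\end{Proposition}

By \eqref{eq:product}, the sum of $\theta$ over all germs is zero. So the proposition follows from the next three lemmas, in which $N\neq0$ in $F$.

\subsection{Proof of Proposition~\ref{prop:rec}}
\begin{Lemma}\label{lm:theta}
Every germ satisfies $\theta=v^+(z)+O(\delta)$.
\end{Lemma}
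\begin{proof}
Let $\Sigma$ be the finite tree spanned by the branching points of the convex hull of the $x_i$. It contains the Gauss point, and its diameter is at most $\delta$. The functions $\log|q'|_\xi$ and $\log|w^dq'|_\xi$ have bounded slopes and are $O(\delta)$ at the Gauss point. Hence
\begin{equation}\label{eq:tree}
\log|q'|_\xi=O(\delta),\qquad\log|w^dq'|_\xi=O(\delta)\qquad\text{for }\xi\in\Sigma .
\end{equation}
The divisors of both forms are supported on the $x_i$, with all orders greater than $-d$. So their norms decrease as $\xi$ moves away from $\Sigma$. We have $|w-z|_\xi\leq\max(|w|_\xi,|z|)$, with equality at the Gauss point. Therefore
\[
\log\|(w-z)^dq'\|=d\,v^+(1/z)+O(\delta).
\]
By Lemma~\ref{lm:norm}(b), the left hand side equals $v(c)$.
\end{proof}

Let $s$ be a coordinate on $Y_F$ which vanishes at $y$.

\begin{Lemma}\label{lm:join}
The sum of $v^+(z)$ over the germs with $\delta=0$ is $h^F_\tau(N)$.
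\end{Lemma}
\begin{proof}
Suppose that $\delta=0$ and $v(z)>0$. By Lemmas~\ref{lm:norm}(c) and \ref{lm:type}, the germ reduces to a cover $\bar f$ of type $\tau$ and degree $N$ over $F$. In particular it lies over $a=y$, and we take $\varepsilon=s(t)$.

Conversely, we count the germs reducing to a given $\bar f$ by means of (F). The local deformations away from $x_1$ must be trivial. At $x_1$, write $\bar f$ as $s=u^{m+e}$. As $m+e$ is invertible, $u$ has a unique lift which vanishes at $x_1$ and makes the deformation a monic polynomial of degree $m+e$. The prescribed fiber over $y$ forces this polynomial to be
\[
s=u^m(u-b)^e .
\]
Its remaining critical point is $u=mb/(m+e)$, with critical value $\gamma b^{m+e}$ for a constant $\gamma\in F^*$. So the germs correspond to the $m+e$ solutions of $\gamma b^{m+e}=\varepsilon$. Each of them has $v(z)=1/(m+e)$.
\end{proof}

The next lemma is the main point. It requires no information on the limit of $f$, which in characteristic $p$ may have inseparable components.

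\begin{Lemma}\label{lm:key}
Every degenerate germ satisfies $v^+(z)\ll\delta$.
\end{Lemma}
\begin{proof}
Let $R=\min_{i\neq1}|x_i|$, so that $\exp(-\delta)\leq R\leq1$. We may assume $|z|<R$. By Lemma~\ref{lm:norm}(a), the function $s\circ f$ is analytic and bounded by $1$ on the disc $\{|w|<R\}$. It has a zero of order $m$ at $0$, and its other zeros have order $e$. So we can write
\[
s\circ f=w^m g^e,\qquad g=\sum_{j\geq0}c_jw^j,\qquad |c_j|R^{j+m/e}\leq1 .
\]
Its derivative is $w^{m-1}g^{e-1}G$, where $G=\sum(m+ej)c_jw^j$. The only zero of $G$ in the disc is $z$, and it is simple. It follows that $|c_0|=|c_1z|$. For $|z|<r<R$, it also follows that the norm of $G$ at radius $r$ is $|c_1|r$, so that the norm of $f^*q_0$ there is $(|c_1|r^{1+m/e})^d$.

The point of radius $R$ belongs to $\Sigma$, and $v(c)=O(\delta)$ since $|z|<1$. Letting $r\to R$ and using \eqref{eq:tree}, we find $C_1=C_1(\tau)$ such that
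\[
|c_1|R^{1+m/e}\geq\exp(-C_1\delta).
\]
Consequently $|c_j|r^j\leq \exp(C_1\delta)(r/R)\,|c_1|r$ for all $j\geq2$ and $r<R$.

Put $R'=R\exp(-C_1\delta)$, and suppose that $|z|<R'$. On the annulus $\{|z|<|w|<R'\}$, the term $c_1w$ dominates all the other terms of $g$. So this annulus has a coordinate $u$, with $|u|=|w|$, in which $s\circ f=c_1^eu^{m+e}$. Glue the disc $\{|u|<R'\}$ to the disc $\Pb^1\setminus\{|w|\leq|z|\}$ along the annulus, and extend $f$ by $s=c_1^eu^{m+e}$. We obtain a cover of type $\tau$ over $\Omega_a$, whose first marked point is $u=0$.

By (H), covers of type $\tau$ form an \'etale $F$-scheme. So the new cover is defined over $F$, and the cross-ratios of its marked points have valuation $0$. But the surgery does not change these valuations. Indeed, with $x_1$ at infinity, they are given by the ratios of the distances between $x_2,\dots,x_n$. These points lie in the second disc, and such ratios are preserved by isomorphisms of discs. Thus $\delta=0$, a contradiction. We conclude that $|z|\geq R'$, that is, $v(z)\leq(C_1+1)\delta$.
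\end{proof}

\subsection{Degenerate germs in characteristic $0$}\label{sec:list}
Over $K$, the germs are described by admissible covers \cite{HM82}. A degenerate germ lies over an orbifold point $a$. The transposition attached to $t$ either joins two cycles of the monodromy around $a$, or cuts one cycle in two. In the second case the source splits into two spheres meeting at a node, which we mark on both. A join involving an unmarked cycle leaves the $x_i$ distinct. So there are three kinds of degenerate germs.
\begin{itemize}
\item[(a)] Two marked cycles are joined. The limit is a cover with $n-1$ marked points.
\item[(b)] A marked cycle is cut. The limit is a pair of covers with $n_1+n_2=n+1$ marked points.
\item[(c)] An unmarked cycle is cut. The limit is a pair of covers $(f_1,f_2)$ with $n_1+n_2=n+2$ marked points.
\end{itemize}
These covers belong to finitely many types of genus $0$. Such a type has at least three marked points, so each of them has fewer than $n$. In (b) and (c) the two degrees add up to $N$. Only cycles of bounded length are involved, so each limit comes from $O(1)$ germs, and $\delta=O(1)$.

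We need the local form of case (c). Let $s$ now be a coordinate at $a$, let $\varepsilon=s(t)$, and write $f_1$ and $f_2$ at the node as $s=u_1^{m'}$ and $s=u_2^{m''}$. Here $m'+m''=e(a)\leq6$. The germs with limit $(f_1,f_2)$ are obtained by (F) from the deformations
\begin{equation}\label{eq:cut}
u_1u_2=b,\qquad s=u_1^{-m''}(u_1-\beta)^{m'+m''},\qquad\text{where}\quad b^{m''}=(-\beta)^{m'+m''},\quad\gamma\beta^{m'}=\varepsilon .
\end{equation}
The critical point is $u_1=-m''\beta/m'$, and $\gamma\beta^{m'}$ is the critical value. The rational number $\gamma$ is a unit in $W$.

\subsection{Comparison of the two characteristics}
Call a germ over $K$ \emph{good} if it is of kind (c) and both $f_1$ and $f_2$ have good reduction.

\begin{Lemma}\label{lm:match}
There is an injection from the good germs to the germs over $\kk$ which preserves $\delta$ and $\theta$.
\end{Lemma}
\begin{proof}
Let $\pi=\varepsilon^{1/360}$ and $S=W[[\pi]]$. Note that $m'm''$ divides $360$. So each of $\beta$ and $b$ in \eqref{eq:cut} is a unit of $W$ times a power of $\pi$. Replacing $u_1^{-1}$ by $u_2/b$ turns $s$ into a polynomial in $u_1,u_2$ over $S$, congruent to $u_1^{m'}+u_2^{m''}$ modulo $\pi$. The covers $f_1,f_2$ and the coordinates $u_1,u_2$ are defined over $W$. Applying (F) over $S$, we see that a good germ comes from a point of $\Hc$ with values in $S[1/\pi]$. Its reduction modulo $p$ is a germ over $\kk$.

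The scheme $\Spec S[1/\pi]$ is connected, and $\Hc\to Y$ is \'etale and separated. So two such points which agree modulo $p$ are equal. Every unit of $S[1/\pi]$ is a power of $\pi$ times a unit of $S$. Hence $c$, $z$ and the $\rho$ have the same valuations in both characteristics.
\end{proof}

\begin{Lemma}\label{lm:degree}
The sum of $\delta$ over the germs over $\kk$ is at most its sum over the germs over $K$.
\end{Lemma}
\begin{proof}
By \eqref{eq:product}, it suffices to show that $\deg\rho_\kk\leq\deg\rho_K$ for each cross-ratio. For general $\bar a\in\kk$, the fiber of $\rho:\Hc\to\Pb^1_W$ over $\bar a$ is finite of length $\deg\rho_\kk$. Since $\Hc$ is a smooth curve over $W$, the map $\rho$ is flat at these points. So if $a\in W$ lifts $\bar a$, the fiber of $\rho_K$ over $a$ has isolated points of total length at least $\deg\rho_\kk$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:sphere}}
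We show by induction on $n$ that every type of genus $0$ is controlled. Proposition~\ref{prop:convex} covers the convex types, and these include all types with $n=3$. If some $\alpha_i$ equals $1$, we can forget $x_i$. This has no effect on good reduction, and there are at most $N$ ways to put the point back. So this case follows from the induction hypothesis. We may therefore assume that $\alpha_1>1$.

By Proposition~\ref{prop:rec} and \S\ref{sec:list}, $h^K_\tau(N)$ is at most a constant times the number of limits of kinds (a), (b) and (c). The induction hypothesis and Lemma~\ref{lm:arith}(b) then give \eqref{eq:point}.

Now let $p\leq M$ and $p\nmid N$. Let $\Delta(N)$ be the sum of $\delta$ over the germs over $K$ which are not good. By Lemmas~\ref{lm:match} and \ref{lm:degree}, the sum of $\delta$ over the germs over $\kk$ which do not come from good germs is at most $\Delta(N)$. Subtract the two instances of \eqref{eq:rec}. The good germs cancel, and the bound $|\theta|\ll\delta$ gives
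\[
\bad_\tau(N)\ll\Delta(N).
\]
We sum over $N\leq M$ and use the induction hypothesis. Germs of kinds (a) and (b) contribute $O(M^{n-3})$. Germs of kind (c) for which $f_1$ or $f_2$ has bad reduction contribute $O(M^{n_1-2}M^{n_2-2}/p)$. Both terms are $O(M^{n-2}/p)$. \qed

\section{Square-tiled surfaces in all genera}\label{sec:squares}
In this section $d=2$, and all the surfaces belong to the stratum fixed in Theorem~\ref{th:squares}. We first treat a generic $\lambda$, by degeneration, and then pass to every $\lambda$.

\subsection{Horizontal layers}
A \emph{layer} is a connected cover $\beta$ of the $s$-line, branched only over $2,-2,\infty$, which has index $2$ above $\pm2$ except possibly at some marked points above $2$. It is the Belyi map of a ribbon graph with edges of length one. Its poles are the faces, and their orders are the perimeters. A layer without marked points is a circle, given by $s=u^c+u^{-c}$.

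Near $\infty$, write $s=U+U^{-1}$ with $U\sim s$. At a pole of order $c$ there are $c$ meromorphic germs $u$ with $U\circ\beta=u^c$. Cut a square-tiled surface along the midlines of its horizontal rows of squares. We see that it amounts to the following algebraic data:
\begin{itemize}
\item a finite collection of layers,
\item a pairing of their poles, each pair having a common order $c$ and representing a row of $c$ squares,
\item for each pair, two such germs $(u,u')$, up to $(\zeta u,\zeta^{-1}u')$ with $\zeta^c=1$.
\end{itemize}
The surface is a translation surface if and only if the forms $\beta^*(ds^2/(s^2-4))$ have square roots with opposite residues at paired poles.

Every order of a pole is one of the circumferences $w_j$ of the maximal horizontal cylinders. Call a surface \emph{resonant} if some combination $\sum\epsilon_jw_j$, with integers $|\epsilon_j|\leq2$, is a nonzero multiple of $p$.

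\begin{Lemma}\label{lm:res}
There are $O(M^D/p)$ resonant surfaces with at most $M$ squares.
\end{Lemma}
\begin{proof}
Fix the $\epsilon_j$ and one of the finitely many cylinder diagrams. The lengths of the horizontal saddle connections range over the positive integer points of a rational cone. By a unimodular subdivision, this set is a finite disjoint union of sets $\{\sum a_iv_i:a_i\in\Z_{\geq1}\}$, with independent nonnegative integer vectors $v_i$. Fix one of these sets, and fix the heights $h_j$ of the cylinders. Up to a bounded factor, the number of surfaces with given lengths is the number $\prod w_j$ of twists.

Put $B_i=M/\sum_jh_jw_j(v_i)$. The surfaces of area at most $M$ lie in the box $1\leq a_i\leq B_i$, and the surfaces in this box have area $O(M)$. Let $\Pi$ be the value of $\prod w_j$ at the corner $(B_i)$. If the box is nonempty, the points with $a_i\geq B_i/2$ show that it contains $\gg\Pi\prod B_i$ surfaces.

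Write $\sum\epsilon_jw_j=\sum\ell_ia_i$, with bounded integers $\ell_i$. If this is a nonzero multiple of $p$ somewhere in the box, there is an $i$ with $\ell_i\neq0$ and $B_i\gg p$. The other coordinates being fixed, the congruence leaves $O(B_i/p)$ values of $a_i$. So it holds for a proportion $O(1/p)$ of the surfaces in the box. We conclude by summing over all the choices, since there are $O(M^D)$ surfaces of area $O(M)$.
\end{proof}

\begin{Lemma}\label{lm:surgery}
There are $O(M^D/p)$ surfaces with at most $M$ squares which have a layer with bad reduction.
\end{Lemma}
\begin{proof}
Let $S$ be such a surface, and $\beta:X\to\Pb^1$ a bad layer, viewed over $K$. By Lemma~\ref{lm:res} we may assume that all the poles have order prime to $p$. Then by (P), the reduction of $\beta$ is inseparable at some preimage $\xi$ of the Gauss point.

For $r>1$ close to $1$, the preimage of $\{1<|s|<r\}$ is a disjoint union of annuli. They correspond to the poles of the reductions of $\beta$, and their degrees are the orders of these poles. Call such an annulus \emph{wild} if $p$ divides its degree, and \emph{tame} otherwise. The annuli adjacent to $\xi$ are wild. Let $V$ be a connected component of $\beta^{-1}\{|s|>1\}$ which contains one of them. Computing the degree of $V$ in two ways gives
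\begin{equation}\label{eq:res}
\sum_{\text{poles in }V}\text{order}\ -\sum_{\text{tame annuli in }V}\text{degree}\ =\sum_{\text{wild annuli in }V}\text{degree}\ \in\ p\,\Z_{>0}.
\end{equation}

A tame annulus of degree $c$ has a coordinate $u$, with $1<|u|<r^{1/c}$, in which $\beta=u^c+u^{-c}$. Cut $X$ open along each tame annulus in $V$, keeping a copy of the annulus on each side. Close the side of small $|u|$ with the disc $\{1<|u|\leq\infty\}$, and the side of $V$ with the disc $\{|u|<r^{1/c}\}$. Extend $\beta$ to both discs by $u^c+u^{-c}$. The result is a collection of layers with the same marked points. Each cut creates two poles of order $c$, with germs $u$ and $u^{-1}$. We pair them, and keep the data at the old poles. This defines a new square-tiled surface $S'$.

The surface $S'$ is connected and has the same singularities as $S$. By the criterion on residues, it is a translation surface if and only if $S$ is. So it lies in the same stratum. The new rows contain at most $\deg\beta\leq2M$ squares. Hence $S'$ has at most $3M$ squares, and it is resonant by \eqref{eq:res}.

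It remains to see that $S'$ comes from $O(1)$ surfaces $S$. The new layer containing $V$ still has inseparable reduction at $\xi$, and its poles have order prime to $p$. So it is not a circle, and it contains a marked point. The layers with marked points have $O(1)$ poles in total. There are therefore $O(1)$ choices for the set of new poles on the side of $V$. This set determines the new pairs and their germs. By analytic continuation, the germs determine the parametrized discs which were added. So the surgery can be undone. We conclude by Lemma~\ref{lm:res}.
\end{proof}

\subsection{Special values of $\lambda$}
We rigidify a cover of type $\tau$ by choosing a formal coordinate $u$ at $x_1$ with $s\circ f=u^{m_1}$, where $s$ is a fixed coordinate at $y_1$. This changes the counts by a factor between $1$ and $m_1$. Let $B=\Pb^1_W\setminus\{0,1,\infty\}$, and let $\lambda:\Hc\to B$ now denote the moduli scheme of rigidified covers of degree $N$ in our stratum. It is \'etale by (H). Let $h$ be its degree over $K$, let $h^*$ be its generic degree over $\kk$, and let $h(a)$ be the cardinality of its fiber over $a\in B(\kk)$.

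\begin{Lemma}\label{lm:special}
We have $\sum_{a\in B(\kk)}(h^*-h(a))\leq h-h^*$.
\end{Lemma}
\begin{proof}
Let $T=\Hc_K$, with smooth completion $\overline T$. Its Euler characteristic is $-h$. In characteristic $p$, the Riemann--Hurwitz formula gives
\[
-\chi(\Hc_\kk)\geq h^*+\sum_a(h^*-h(a)).
\]
So it suffices to show that $-\chi(\Hc_\kk)\leq-\chi(T)$.

A component $Z$ of $\Hc_\kk$ defines a point $\xi$ of $\overline T^{\rm an}$ above the Gauss point. The directions at $\xi$ are the points of the smooth completion $\overline Z$. We claim that if $P\in\overline Z\setminus Z$, the component of $\overline T^{\rm an}\setminus\{\xi\}$ in the direction $P$ is not a disc contained in $T^{\rm an}$.

Suppose that it is. On this disc $\lambda$ omits $0,1,\infty$, so it maps the disc into the residue disc of a point of $B(\kk)$. In particular the disc contains no preimage of the Gauss point. Let $\mathcal T$ be the normalization of $\Pb^1$ in $T$, over a finite extension of $W$ for which the special fiber is reduced. Then $\Hc$ is open in $\mathcal T$. The image of $P$ in $\mathcal T$ lies over $B$, and the closure of $Z$ is the only component of the special fiber through it. So all the codimension one points of $\mathcal T$ which specialize to $P$ belong to $\Hc$. By purity of the branch locus, $\mathcal T\to B$ is \'etale at $P$, and the local ring at $P$ is regular. By (P), the universal cover extends over this ring, together with its rigidification. Hence $P\in Z$, which proves the claim.

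The complement of the minimal skeleton of $T$ is a union of discs. Since $Z$ has at least three punctures, the claim shows that $\xi$ lies on this skeleton, and that its valency $n_\xi$ is at least the number of punctures of $Z$. Thus $2g_\xi-2+n_\xi\geq-\chi(Z)$. The numbers $2g_\xi-2+n_\xi$ are nonnegative on the skeleton, and their sum is $-\chi(T)$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{th:squares}}
As $\lambda\to0$, the curve $Y$ degenerates to two lines, each with two orbifold points. In characteristic $0$, the points of $\Hc$ over the Puiseux field at $\lambda=0$ are the smoothings of the admissible covers of this nodal curve. They are in bijection with the rigidified square-tiled surfaces. The components over the line containing $y_1$ are the layers, and those over the other line are the circles given by the midlines of the rows.

Suppose that all the layers of a surface have good reduction and poles of order prime to $p$. Then its admissible cover extends to a tame admissible cover over $W$. By \cite{We99}, each of its smoothings is defined over $W[[\lambda^{1/l}]]$, for some $l$ prime to $p$. As in the proof of Lemma~\ref{lm:match}, distinct smoothings remain distinct modulo $p$. So $h^*$ is at least the number of these rigidified surfaces. Lemmas~\ref{lm:res} and \ref{lm:surgery} give
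\[
\sum_{N\leq M}(h-h^*)\ll M^D/p .
\]
By Lemma~\ref{lm:special}, we have $h-h(a)\leq2(h-h^*)$ for every $a\in B(\kk)$. If $a$ is the reduction of $\lambda$, then $h-h(a)$ is the number of rigidified covers with bad reduction. The theorem follows. \qed

\appendix
\section{A result on arithmetic functions}\label{sec:app}
\begin{Lemma}\label{lm:arith}
Let $u,u'\in\Uc$. With constants depending only on $u$ and $u'$, we have
\begin{itemize}
\item[(a)] $\sum_{N\leq M}u(N)\ll M$ and $\sum_{N\leq M,\ p|N}u(N)\ll M/p$,
\item[(b)] $\sum_{N_1+N_2=N}u(N_1)u'(N_2)\ll N\sigma_{-1}(N)$.
\end{itemize}
\end{Lemma}
\begin{proof}
(a) The first bound is clear. For $\sigma_{-1}$, the second follows from $\sigma_{-1}(pN)\leq2\sigma_{-1}(N)$. For $r_Q$, write $Q=Q_0/c$ with $Q_0$ and $c$ integral, and assume that $p$ is large. The vectors with $p\mid Q_0$ form a union of at most two lattices. Their nonzero vectors satisfy $Q_0\geq p$, so $O(M/p)$ of them satisfy $Q\leq M$.

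(b) For two forms $Q,Q'$, the sum is at most the number of representations of $N$ by $Q\oplus Q'$. This is a Fourier coefficient of a modular form of weight $2$, so it is $O(N\sigma_{-1}(N))$. If $u=u'=\sigma_{-1}$, use the Cauchy--Schwarz inequality and the bounded mean square of $\sigma_{-1}$. In the mixed case, use $\sigma_{-1}(l)\leq2\sum_{a|l,\,a\leq\sqrt l}1/a$. Fixing one variable shows that the congruence $Q_0\equiv cN \pmod a$ has $O(a^{7/4})$ solutions. For $a\leq\sqrt N$, each class modulo $a$ contains $O(N/a^2)$ vectors with $Q\leq N$. So the sum is $\ll\sum_a Na^{-5/4}\ll N$.
\end{proof}

\end{document}
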